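\documentclass[12pt,english,a4paper]{smfart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}


\title[Invariant subvarieties and formal groups]{Invariant subvarieties of nonarchimedean dynamical systems and formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the bounded analytic relations that are preserved by finitely many invertible $p$-adic power series whose reductions have infinite order. These relations involve the variables two at a time, unless some of the series have iterates that are isogenous to an automorphism of a formal group, and the additional relations then come from the group law. The classification also holds in characteristic $p$, and it extends to series in several variables.
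\end{abstract}

\maketitle

\setlength{\baselineskip}{18pt}

\section*{Introduction}

Let $K$ be a complete discretely valued field, with ring of integers $\OO_K$, uniformizer $\pi$ and perfect residue field $k$ of characteristic $p>0$. The main examples are the finite extensions of $\Qp$ and the field $k(\!(\pi)\!)$. Lubin's article \cite{L94} suggests that when an invertible power series over $\OO_K$ has an unexpected symmetry, a formal group is responsible for it. The symmetry that he considers is a commuting noninvertible series. When the iterates of that series have simple roots, the formal group was constructed over $\Zp$ by Specter \cite{Sp} in height one and by Berger \cite{B19} in every finite height. Berger also treats many ramified base rings and some semi-conjugate cases, and Debaisieux \cite{De} has recently treated pairs of height one over any $p$-adic field.

In this article there is no noninvertible series. We consider all the relations, in any number of variables, that invertible series can preserve. We prove that a relation which cannot be reduced to relations between pairs forces the existence of a formal group, and that it comes from the group law.

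An \emph{invertible series in $d$ variables} is an automorphism of $D^d = \Spf \OO_K\dcroc{X_1,\hdots,X_d}$ that fixes the origin. A \emph{variety} is a formal scheme $Z = \Spf \OO(Z)$, where $\OO(Z)$ is an $\OO_K$-flat quotient of some $\OO_K\dcroc{X_1,\hdots,X_n}$ such that $\OO(Z) \otimes_{\OO_K} \OO_L$ is a domain for every finite extension $L$ of $K$. We write $\dim Z$ for its dimension relative to $\OO_K$, and $\MM$ for the maximal ideal of $\OO(Z)$. We say that an automorphism $u$ of $Z$ is \emph{wild} if
\begin{itemize}
\item[(W1)] for every $N \geq 1$, some iterate of $u$ acts trivially on $\OO(Z)/\MM^N$;
\item[(W2)] for every $m \geq 1$, the fixed locus of $u^{\circ m}$ in the special fiber of $Z$ has dimension $0$.
\end{itemize}
Condition (W1) is automatic if $k$ is finite. In that case, an invertible series in one variable is wild if and only if its reduction has infinite order. This holds for the invertible series of Lubin's commuting pairs of finite height (example \ref{lubwild}). A closed subvariety is \emph{periodic} if it is invariant under an iterate of $u$.

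An \emph{isogeny} between two invertible series $u$ and $v$ in $d$ variables is a $d$-dimensional subvariety of $D^d \times D^d$, defined over a finite extension of $K$, which is periodic for $u \times v$ and finite over both factors. The graph of a finite semi-conjugacy is an example. We say that $u$ is \emph{of group type} if one of its iterates is isogenous to an automorphism of a commutative formal group. Such an automorphism preserves the graph of the group law, and our first theorem is a converse to this.

\begin{enonce*}{Theorem A}
Let $u_1$, $u_2$ and $u_3$ be wild invertible series in $d$ variables. Suppose that $u_1 \times u_2 \times u_3$ has a periodic subvariety $Z \subset D^d \times D^d \times D^d$ of dimension $2d$, whose three projections to $D^d \times D^d$ are finite.

Then there exist a finite extension $L$ of $K$, a commutative formal group $S$ of dimension $d$ over $\OO_L$, a wild automorphism $a$ of $S$ and $m \geq 1$, such that each $u_i^{\circ m}$ is isogenous to $a$.
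\end{enonce*}

The variety $Z$ may be singular, and its projections may be wildly ramified or inseparable. In the simplest case no isogeny is needed (proposition \ref{loop}).

\begin{enonce*}{Criterion A}
Let $u$ be a wild invertible series in $d$ variables. If $h : D^d \times D^d \to D^d$ satisfies $h(X,0)=h(0,X)=X$ and $h(u(X),u(Y)) = u(h(X,Y))$, then $h$ is a commutative formal group law.
\end{enonce*}

Our second theorem says that two wild automorphisms can only be related through a common factor.

\begin{enonce*}{Theorem B}
Let $u_1$ and $u_2$ be wild automorphisms of two varieties $Z_1$ and $Z_2$, and let $Z \subset Z_1 \times Z_2$ be a subvariety that is invariant under $u_1 \times u_2$ and dominates both factors. Then there is an equivariant diagram of dominant maps of varieties
\[ Z_1 \leftarrow Z_1' \to Z_0 \leftarrow Z_2' \to Z_2, \]
in which the maps $Z_i' \to Z_i$ are finite and $\dim Z_0 = \dim Z_1 + \dim Z_2 - \dim Z$, such that $Z$ is an irreducible component of the image of $Z_1' \times_{Z_0} Z_2'$.
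\end{enonce*}

We say that an invertible series $u$ in $d$ variables is \emph{primitive} if, over every finite extension of $K$, no iterate of $u$ fits in an equivariant diagram of dominant maps $D^d \leftarrow Z' \to Z_0$ with $Z' \to D^d$ finite and $0 < \dim Z_0 < d$. Every series in one variable is primitive. Theorems A and B lead to the following classification, which is our main result.

\begin{enonce*}{Theorem C}
Let $u_1,\hdots,u_n$ be primitive wild invertible series, acting on polydisks $D_1,\hdots,D_n$, and let $Z \subset D_1 \times \cdots \times D_n$ be a periodic subvariety that dominates every factor. Then there is a partition of $\{1,\hdots,n\}$ such that $Z = \prod_J Z_J$, where for each part $J$ the subvariety $Z_J$ of $\prod_{j \in J} D_j$ has one of the following properties.
\begin{enumerate}
\item The projection $Z_J \to D_j$ is finite for all $j \in J$.
\item Over a finite extension of $K$, there are a commutative formal group $S$, a wild automorphism $a$ of $S$, an integer $m \geq 1$, isogenies $C_j$ between $u_j^{\circ m}$ and $a$ for $j \in J$, and a periodic subgroup $H$ of $S^J$, such that $Z_J$ is an irreducible component of the image of $H$ by the correspondence $\prod_{j \in J} C_j$.
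\end{enumerate}
\end{enonce*}

\begin{enonce*}{Corollary C}
If $u(X) \in X \cdot \OO_K\dcroc{X}$ is a wild invertible series that is not of group type, then every subvariety of $D^n$ that is periodic for $u \times \cdots \times u$ is a product of points and curves. In particular, a series $h \in \OO_K\dcroc{X_1,\hdots,X_n}$ such that $h(0)=0$ and $h(u(X_1),\hdots,u(X_n)) = u(h(X_1,\hdots,X_n))$ involves at most one of the variables.
\end{enonce*}

One can often see on the multipliers that a series is not of group type (proposition \ref{mult}). This is the case for $(1+p)X+X^2$ over $\Zp$ when $p \neq 3$.

\begin{enonce*}{Criterion C}
If $u(X) \in X \cdot \OO_K\dcroc{X}$ is of group type, and if $\lambda$ and $\lambda'$ are the multipliers of two periodic points of $u$, then $\lambda^i = (\lambda')^j$ for some $i,j \geq 1$.
\end{enonce*}

Condition (W2) cannot be dropped: the series $(1+p)X$ preserves every cone, for instance $X_1X_2=X_3X_4$. Theorems A and C also hold over $k$ itself (remark \ref{field}). They therefore apply to every element of infinite order of the Nottingham group, that is, by \cite{W04}, to the Galois action on the field of norms of any totally ramified $\Zp$-extension of a local field. This gives a form of Lubin's principle modulo $p$, where the original form fails since every series over $\mathbf{F}_p$ commutes with $X^p$. Note that the graph of a commuting noninvertible series is an isogeny and falls under case (1) of theorem C, so that Lubin's conjecture on commuting pairs is not part of our results.

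Earlier results on invariant formal subvarieties assume that the group is given. Chai \cite{C08} proved that an irreducible subvariety of a $p$-divisible formal group in characteristic $p$, which is stable under a strongly nontrivial action of a $p$-adic Lie group, is a subgroup. This has been extended to varieties that are assembled from $p$-divisible groups (see \cite{C24} and \cite{DH}). Series that commute with an automorphism of a given formal group are determined in \cite{LS} and \cite{B18}. Theorem A constructs the group, with no assumption on its height or its dimension, or on the ramification of $K$. The rigidity statement that we need (proposition \ref{rigid}) is a variant of Chai's, and we give a short independent proof of it.

Theorem C is modelled on the description by Medvedev and Scanlon \cite{MS} of the invariant subvarieties of split polynomial maps, which rests on the trichotomy theorem for difference fields of \cite{CH} and \cite{CHP}. Unlike \cite{MS}, we do not list the invariant curves. In the language of model theory, theorem B is a modularity statement and theorem A plays the part of the group configuration theorem. The idea of deducing modularity from the descent of invariant linear subspaces is that of Pillay and Ziegler \cite{PZ}. These algebraic results do not apply to rings of power series, and our proofs use only commutative algebra. The formal group of theorem A is obtained as the group of those infinitesimal automorphisms, of a finite cover of the boundary of the polydisk, that commute with some iterate.

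The general properties of wild automorphisms are established in \S\ref{wild}. Theorems A, B and C are proved in \S\ref{groups}, \S\ref{factors} and \S\ref{classif} respectively.

\section{Wild automorphisms}
\label{wild}

A map of varieties $Z \to Z'$ is \emph{dominant} if $\OO(Z') \to \OO(Z)$ is injective. In general, its \emph{image} is the subvariety defined by the kernel. Its \emph{closed fiber} is $\Spec (\OO(Z) \otimes_{\OO(Z')} k)$, and the map is finite if and only if the closed fiber has dimension $0$. A variety of dimension $d$ has a finite dominant map to $D^d$, so that its points with values in the rings $\OO_L$ are Zariski dense.

The reduced irreducible components that are flat over $\OO_K$ of a closed subscheme of $D^n$ become varieties after a finite extension of $K$, as one sees by induction on their degrees over some $D^d$. We make such extensions without comment. The components of an invariant subscheme are periodic. In particular, taking a component of a composite correspondence shows that being isogenous is an equivalence relation.

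\begin{lemm}
\label{prod}
Products and normalizations of varieties are varieties.
\end{lemm}

\begin{proof}
The ring $\OO(Z_1)$ embeds in a finite free module over some $\OO_K\dcroc{X}$, so that by flat base change $\OO(Z_1 \times Z_2)$ embeds in a finite free $\OO(Z_2)\dcroc{X}$-module. If $f$ and $g$ are nonzero functions on $Z_1 \times Z_2$, there is therefore a point $z \in Z_2(\OO_L)$ such that $f(\cdot,z)$ and $g(\cdot,z)$ are nonzero in the domain $\OO(Z_1) \otimes \OO_L$. Hence $fg \neq 0$, and the same argument applies after extending $K$.

The normalization $R$ of $\OO(Z)$ is finite over $\OO(Z)$ and local, and $R \otimes \OO_L$ is contained in the fraction field of $\OO(Z) \otimes \OO_L$. In particular $R$ contains no nontrivial unramified extension of $\OO_K$, so that its residue field is $k$.
\end{proof}

If $u$ is an automorphism of $Z$, we write $\sigma$ for the automorphism $f \mapsto f \circ u$ of $\OO(Z)$, and for the maps that it induces. A semilinear automorphism of a finite $\OO(Z)$-module $M$ is \emph{recurrent} if for every $N$, one of its powers acts trivially on $M/\MM^N M$. Iterates and products of wild automorphisms are wild, and so are their restrictions to invariant subvarieties. We use Chevalley's lemma several times: in a finite module over a complete Noetherian local ring, a decreasing sequence of submodules whose intersection is zero tends to zero for the $\MM$-adic topology.

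\begin{lemm}
\label{transfer}
Let $Z \to Z'$ be a dominant equivariant map.
\begin{enumerate}
\item An invertible series satisfies (W1) if its Jacobian matrix at $0$ has finite order modulo $\pi$.
\item If (W1) holds for $Z$, then it holds for $Z'$ and for the normalization of $Z$.
\item If $Z \to Z'$ is finite, then (W2) holds for $Z$ if and only if it holds for $Z'$.
\end{enumerate}
\end{lemm}

\begin{proof}
In (1), a power of $\sigma$ is trivial on $\MM/\MM^2$. It is then unipotent on $\OO(D^d)/\MM^N$, which is killed by a power of $p$, so that it has finite order there.

The first claim of (2) follows from Chevalley's lemma. If $R$ is the normalization of $\OO(Z)$, take $\delta \neq 0$ such that $\delta R \subset \OO(Z)$. For $b \in R$ we have $\delta \cdot (\sigma^m b - b) = (\sigma^m(\delta b) - \delta b) - (\sigma^m \delta - \delta) \cdot \sigma^m b$, and the second claim follows from the Artin-Rees lemma.

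In (3), the fixed locus in $Z$ is finite over the fixed locus in $Z'$. Conversely, suppose that an iterate acts trivially on an integral curve in the special fiber of $Z'$. A further iterate preserves a curve above it, and acts on that curve through a finite group.
\end{proof}

Let $u$ be a wild automorphism of $Z$, and let $R = \OO(Z)$ and $F = \Frac R$. If $\qq$ is a prime ideal of $R$ that contains $\pi$, let $\kappa = \Frac(R/\qq)$ and $\kappa_0 = \bigcap_r \kappa^{p^r}$. The nonzero elements of $\kappa_0$ are units in the normalization of $R/\qq$, and $\kappa_0$ is the coefficient field of that ring. It is a finite extension of $k$.

\begin{prop}
\label{noinv}
If $\sigma(\qq)=\qq$, then every element of $\kappa$ that is fixed by a power of $\sigma$ belongs to $\kappa_0$.
\end{prop}

\begin{proof}
Write $\overline{R} = R/\qq = k\dcroc{X_1,\hdots,X_n}/I$, let $x_i$ be the image of $X_i$, and let $d = \dim \overline{R}$. Suppose that $g \in \kappa \setminus \kappa_0$ is fixed by a power of $\sigma$. After extracting $p$-th roots, we can assume that $g \notin \kappa^p$, so that $dg \neq 0$. The space $\Omega_{\kappa/k}$ is the quotient of $\kappa^n$ by the gradients of the elements of $I$, and it has dimension $d$ since $[\kappa:\kappa^p]=p^d$. Write $g=a(x)/b(x)$. There exist $f_1,\hdots,f_{n-d} \in I$ such that the matrix whose rows are $b \nabla a - a \nabla b, \nabla f_1,\hdots,\nabla f_{n-d}$ has a minor $\mu \in \overline{R}$ of size $n-d+1$ that is nonzero.

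Take $N \geq 1$ and choose $m$ such that $\sigma^m(g)=g$ and $\xi_i = \sigma^m(x_i) - x_i \in \MM^N$ for all $i$. By (W2), the ideal $(\xi) = (\xi_1,\hdots,\xi_n)$ of $\overline{R}$ is $\MM$-primary. Expanding the equations
\[ b(x) a(x+\xi) - a(x) b(x+\xi) = 0 \quad\text{and}\quad f_j(x+\xi)-f_j(x) = 0 \]
gives $n-d+1$ linear relations between the $\xi_i$, which are congruent modulo $(\xi)$ to the above rows. Their exterior product is a cycle $z$ of degree $n-d+1$ in the Koszul complex of $\xi$, and one of the coordinates of $z$ is congruent to $\pm\mu$ modulo $(\xi)$.

We now use an argument of Roberts \cite{R76}. The Koszul homology has finite length, so that there is a spectral sequence $H_i(\xi;H^j_\MM(\overline{R})) \Rightarrow H_{i-j}(\xi;\overline{R})$. If $i-j=n-d+1$ and $i \leq n$, then $j<d$. By local duality, $H^j_\MM(\overline{R})$ is killed by some $c_j \neq 0$ if $j<d$. Therefore $c=c_0 \cdots c_{d-1}$, which does not depend on $N$, kills $H_{n-d+1}(\xi;\overline{R})$. The cycle $cz$ is then a boundary, so that $c\mu \in (\xi) \subset \MM^N$. As this holds for all $N$, we get $c\mu=0$, a contradiction.
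\end{proof}

Recall that in a vector space with a semilinear automorphism, fixed vectors that are linearly independent over the fixed field are linearly independent.

Let $Z \to Z'$ be a dominant equivariant map, let $B = \OO(Z') \subset R$, and let $\qq$ be a minimal prime over $\MM_B R$. Let $e$ be the height of $\qq$, so that $e \leq \dim B$. By prime avoidance, there are $b_1,\hdots,b_e \in \MM_B$ that form a system of parameters of $R_\qq$. Let $J$ be the ideal of $B$ that they generate.

\begin{lemm}
\label{length}
Let $V$ be an $F$-vector space with a semilinear automorphism $\sigma$, and let $M \subset V$ be a finite $B$-module on which $\sigma$ induces a recurrent automorphism. If $\widetilde{M} = R_\qq \cdot M$, then there exists $n_0$ such that for all $n$,
\[ \ell_B(M/J^n M) \leq [\kappa_0:k] \cdot \ell_{R_\qq}(\widetilde{M}/J^{n+n_0} \widetilde{M}). \]
\end{lemm}

\begin{proof}
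Take $\nu$ such that $\qq^\nu R_\qq \subset J R_\qq$. We can replace $\sigma$ by a power that preserves $\qq$ and is trivial on $\kappa_0$ and on $B/\MM_B^\nu$. It then preserves $J R_\qq$. Filter $\widetilde{M}$ by the submodules $\widetilde{M}^{n,j} = \qq^j J^n \widetilde{M} + J^{n+1} \widetilde{M}$ for $0 \leq j \leq \nu$, so that $\widetilde{M}^{n,\nu} = \widetilde{M}^{n+1,0}$, and let
\[ G = \bigoplus_{n \geq 0} \bigoplus_{0 \leq j < \nu} \widetilde{M}^{n,j}/\widetilde{M}^{n,j+1}. \]
This is a finite module over the polynomial ring $\kappa[\beta_1,\hdots,\beta_e]$, where $\beta_i$ acts by $b_i$ and raises $n$ by $1$. Let $G_0 \subset G$ be the graded module of $M$ for the induced filtration. It is a $k[\beta]$-submodule of $G$.

Since $\sigma$ is recurrent on $M$, every element of $G_0$ is fixed by a power of $\sigma$. By proposition \ref{noinv}, the map $\kappa \otimes_{\kappa_0} \kappa_0 G_0 \to G$ is therefore injective. This has two consequences. First, if $M_n = M \cap J^n \widetilde{M}$, then $\ell_B(M/M_n) \leq [\kappa_0:k] \cdot \ell_{R_\qq}(\widetilde{M}/J^n \widetilde{M})$. Second, $\kappa_0 G_0$ is finite over $\kappa_0[\beta]$, so that $G_0$ is finite over $k[\beta]$.

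Suppose that $G_0$ is generated in degrees $n \leq n_0$. For $n>n_0$ we have $M_n = J M_{n-1} + M_{n+1}$, and hence $M_n = J M_{n-1} + M_{n'}$ for all $n' \geq n$. As $\bigcap_{n'} M_{n'} = 0$, Chevalley's lemma gives $M_n = J M_{n-1}$. Therefore $M_{n+n_0} \subset J^n M$, and the lemma follows.
\end{proof}

\begin{theo}
\label{descent}
Let $u$ be a wild automorphism of $Z$, and let $Z \to Z'$ be a dominant equivariant map. Let $B = \OO(Z')$ and $F = \Frac \OO(Z)$.
\begin{enumerate}
\item The closed fiber of $Z \to Z'$ has dimension $\dim Z - \dim Z'$.
\item If $M$ is a finite $B$-module with a recurrent semilinear automorphism $\sigma$, then every $\sigma$-stable subspace $W$ of $M \otimes_B F$ is defined over the algebraic closure of $\Frac B$ in $F$.
\end{enumerate}
\end{theo}

\begin{proof}
Lemma \ref{length} applied to $B \subset F$ shows that $B/J$ has finite length, so that $e = \dim B$. Since $R$ is a catenary domain, we have $\dim R/\qq = \dim R - \dim B$, which proves (1).

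We can now compare the leading terms of the two Hilbert-Samuel polynomials in lemma \ref{length}. This gives a constant $c$ such that $\rk_B M \leq c \cdot \dim_F V$ for all $M$ and $V$ as in that lemma. In (2), let $r$ be the codimension of $W$. For $i \geq 1$, we apply this inequality to the image of $(\wedge^r M)^{\otimes i}$ in the line $(\wedge^r((M \otimes_B F)/W))^{\otimes i}$. We find that the monomials of degree $i$ in the Pl\"ucker coordinates of $W$ span a vector space of dimension at most $c$ over $\Frac B$. As this holds for all $i$, the ratios of these coordinates are algebraic over $\Frac B$.
\end{proof}

\begin{exem}
\label{lubwild}
Let $K$ be a finite extension of $\Qp$, and let $u(X) \in X \cdot \OO_K\dcroc{X}$ be an invertible series such that $u'(0)$ is not a root of unity. Suppose that $u$ commutes with a noninvertible series $f(X) \in X \cdot \OO_K\dcroc{X}$ such that $f'(0) \neq 0$ and $f \not\equiv 0 \bmod{\pi}$. By theorem 6.3 of \cite{L94}, we have $f' \equiv 0 \bmod{\pi}$. If we had $u^{\circ m} = X + \pi^c w$ with $c \geq 1$ and $w \not\equiv 0 \bmod{\pi}$, then commutation would give $w \circ f \equiv f' \cdot w \equiv 0 \bmod{\pi}$, which is impossible. Hence $u$ is wild.
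\end{exem}

\section{Formal groups}
\label{groups}

In this section, $A$ denotes an Artinian local $\OO_K$-algebra with residue field $k$, and tensor products are over $\OO_K$. We start with criterion A, which shows that a formal group with a wild automorphism is always commutative.

\begin{prop}
\label{loop}
Let $u$ be a wild invertible series in $d$ variables. If $h : D^d \times D^d \to D^d$ satisfies $h(X,0)=h(0,X)=X$ and $h(u(X),u(Y)) = u(h(X,Y))$, then $h$ is a commutative formal group law.
\end{prop}

\begin{proof}
Write $x \cdot y = h(x,y)$, and let $x \backslash z$ be the power series $y$ that solves $x \cdot y = z$. Take $y,z \in \MM_A^d$ and let $c(X)$ be either $X \backslash ((X \cdot y) \cdot z)$ or $X \backslash (y \cdot X)$. The coefficients of $c(X)$ belong to $\MM_A$. By (W1), there is an iterate $v$ of $u$ that fixes $y$, $z$ and $c(X)$, and then $c(v(X)) = v(c(X)) = c(X)$. By proposition \ref{noinv} and induction on the length of $A$, the series $c(X)$ is constant. Its value at $0$ is $y \cdot z$ in the first case and $y$ in the second. Hence $(X \cdot y) \cdot z = X \cdot (y \cdot z)$ and $y \cdot X = X \cdot y$, for all $A$, $y$ and $z$.
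\end{proof}

\begin{lemm}
\label{taylor}
Let $\phi : \OO_K\dcroc{X_1,\hdots,X_n} \to B$ be a map of $\OO_K$-algebras, and let $I$ be a nilpotent ideal of $B$ that contains $\pi$. If $h \in I^{\oplus n}$, then there is a unique map of $\OO_K$-algebras $\phi'$ such that $\phi' \equiv \phi \bmod{I}$ and $\phi'(X)=\phi(X)+h$.
\end{lemm}

\begin{proof}
Taylor's formula defines $\phi'$. It is unique because $k\dcroc{X} = k\dcroc{X}^p[X]$, so that $\Omega_{\OO_K\dcroc{X}/\OO_K[X]}$ is $\pi$-divisible and has no nonzero map to a module killed by a power of $\pi$.
\end{proof}

We now prove theorem A. Let $X$, $Y$ and $T$ be the coordinates on the three copies of $D^d$, let $u = u_1 \times u_2 \times u_3$, and let $R=\OO(Z)$ and $F = \Frac R$. We are free to extend $K$ and to replace $u$ by an iterate, and we assume that $Z$ is invariant. The subscheme $Z \cap \{Y=0\}$ is invariant, and it is finite and surjective over the two other factors. One of its components is therefore an isogeny between $u_1$ and $u_3$. Likewise $u_2$ is isogenous to $u_3$, and it is enough to prove the theorem for $u_3$.

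We can assume that $F$ is separable over $\Frac \OO_K\dcroc{X,T}$. Indeed, if $K$ has characteristic $p$, we replace $K$ by $K^{1/q}$, the variables $X$ and $T$ by $X^{1/q}$ and $T^{1/q}$, and $R$ by the subring of $R^{1/q}$ generated by $R$ and $\OO_K\dcroc{X,T}^{1/q}$, where $q$ is a large power of $p$. This replaces $u_1$ and $u_3$ by isogenous wild series.

Let $\cE_X$ be the completion of $\Frac \OO_K\dcroc{X}$ for the $\pi$-adic valuation, and define $\cE_Y$ in the same way. We extend the automorphism $\sigma : f(X) \mapsto f(u_1(X))$ to $\cE_X$, and then to an algebraic closure of $\cE_X$. It preserves the valuation. A \emph{ball} is a set of the form $t_0 + \pi^c \OO_K^d$, with $t_0 \in \pi \OO_K^d$ and $c \geq 1$. Every ball is Zariski dense in $D^d$, and by (W1) it is preserved by an iterate of $u_3$.

\begin{lemm}
\label{family}
After replacing $u$ and $\sigma$ by iterates, there exist a ball $U$ preserved by $u_3$, a finite separable $\sigma$-stable extension $\cE$ of $\cE_X$, and maps $\phi_t : R \to \OO_\cE$ for $t \in U$, such that
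\begin{enumerate}
\item $\phi_t$ is a ring map that extends $f(X,T) \mapsto f(X,t)$;
\item $\phi_t \bmod{\pi^N}$ is a locally constant function of $t$ for all $N$, which is constant for $N=1$;
\item $\phi_t \sigma = \sigma \phi_{u_3(t)}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\theta \in R$ generate $F$ over $\Frac \OO_K\dcroc{X,T}$, let $P(X,T,\Theta)$ be its minimal polynomial and let $\Delta(X,T) \neq 0$ be the discriminant of $P$. We have $\Delta R \subset \OO_K\dcroc{X,T}[\theta]$. Choose $t_0 \in \pi \OO_K^d$ such that $\Delta(X,t_0) \neq 0$, and let $\cE$ be the splitting field of $P(X,t_0,\Theta)$ over $\cE_X$. By Hensel's lemma, for $t$ in a small ball $U$ around $t_0$, the roots of $P(X,t,\Theta)$ are distinct, belong to $\cE$ and depend continuously on $t$. They give maps $\phi_{i,t} : R \to \OO_\cE$, which are all the extensions of $f(X,T) \mapsto f(X,t)$ with values in the algebraic closure of $\cE_X$. Since $R$ is a finite $\OO_K\dcroc{X,T}$-module, $\phi_{i,t} \bmod{\pi^N}$ is locally constant. Take $N_0 \geq 1$ such that the $\phi_{i,t_0}$ are distinct modulo $\pi^{N_0}$, and shrink $U$ so that each $\phi_{i,t} \bmod{\pi^{N_0}}$ is constant. We can assume that $u_3(U)=U$.

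The map $\sigma^{-1} \phi_{i,t} \sigma$ extends $f(X,T) \mapsto f(X,u_3(t))$, so that it is equal to $\phi_{\rho(i),u_3(t)}$ for some permutation $\rho$. This implies that $\cE$ is stable under $\sigma$. By the choice of $N_0$, the permutation $\rho$ does not depend on $t$, and it becomes trivial if we pass to an iterate. We then take $\phi_t = \phi_{1,t}$.
\end{proof}

We can replace $U$ by any smaller ball, if we pass to a further iterate. Let $E$ be the residue field of $\cE$, and let $\psi_t$ be the restriction of $\phi_t$ to $\OO_K\dcroc{Y}$. The image of $R$ in $E$ is finite over $k\dcroc{X} \subset E$, so that it has dimension $d$, and it is also finite over $k\dcroc{Y}$. Hence $k\dcroc{Y} \to E$ is injective, and $E$ is finite over $\Frac k\dcroc{Y}$. The map $\psi_t$ therefore extends to $\cE_Y$, and $[\cE : \psi_t(\cE_Y)]$ is finite and independent of $t$. Let $\cE'_t$ be the separable closure of $\psi_t(\cE_Y)$ in $\cE$.

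\begin{lemm}
\label{insep}
After shrinking $U$, the field $\cE'_t$ does not depend on $t$.
\end{lemm}

\begin{proof}
We can assume that $K=k(\!(\pi)\!)$, since otherwise $\cE'_t=\cE$. Let $q$ be a power of $p$ such that $\cE^q \subset \cE'_t$ for all $t$, and let $\cE_0 = \cE^q[\pi]$. As $\cE_Y = \cE_Y^q[\pi,Y]$, the field $\cE'_t$ is both separable and purely inseparable over $\cE_0[\phi_t(Y)]$, so that $\cE'_t = \cE_0[\phi_t(Y)]$.

Let $F_0 = F^q[\pi,T]$, let $B = \OO_K\dcroc{X_1^q,\hdots,X_d^q}$ and let $M = \OO_K\dcroc{X}$. By separability, $(\pi,X,T)$ is a $p$-basis of $F$, so that $F = M \otimes_B F_0$. Both $F_0$ and the $F_0$-subspace $F_0[Y]$ of $M \otimes_B F_0$ are stable under $\sigma$. We apply (2) of theorem \ref{descent} to $F_0[Y] \otimes_{F_0} F \subset M \otimes_B F$. The smallest field of definition of this subspace is contained in $F_0$ and is algebraic over $\Frac B$. Therefore $F_0[Y] = F_0[e_1,\hdots,e_r]$, where the $e_j \in F$ are algebraic over $\OO_K\dcroc{X}$.

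Let $\delta \in R \setminus \{0\}$ be a common denominator of the finitely many elements of $F$ that are needed to express the $Y_i$ and the $e_j$ in terms of each other. Since $\delta$ divides a nonzero element of $\OO_K\dcroc{X,T}$, we have $\phi_t(\delta) \neq 0$ on some smaller ball. On that ball, $\cE'_t = \cE_0[\phi_t(e_1),\hdots,\phi_t(e_r)]$. Each $\phi_t(e_j)$ depends continuously on $t$ and is a root of a fixed nonzero polynomial over $\OO_K\dcroc{X}$, so that it is locally constant.
\end{proof}

Let $\cE' = \cE'_t$, and let $\cA$ be its ring of integers and $E'$ its residue field. By (3) of lemma \ref{family}, $\cE'$ is stable under $\sigma$. We now use Epp's theorem (\cite{E73}, corrected in \cite{K03}): if $\cE'/K$ is an extension of complete discretely valued fields such that $\bigcap_r (E')^{p^r}$ is separable algebraic over $k$, then there is a finite extension $L$ of $K$ such that $\cE' L/L$ has ramification index $1$. The hypothesis holds since $E'$ is finite over $\Frac k\dcroc{Y}$. We can enlarge $L$ inside $\cE' L$, so that its residue field is algebraically closed in that of $\cE' L$. We replace $K$, $\cE$ and $\cE'$ by $L$, $\cE L$ and $\cE' L$, we pass to an iterate so that $\sigma$ is trivial on $L$, and we extend the $\phi_t$ by linearity. The set $U$ is not enlarged; it is still Zariski dense.

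We now have $\cA/\pi\cA = E'$, and $\cE'$ is still separable over each $\psi_t(\cE_Y)$. If an element of $E'$ is fixed by a power of $\sigma$, then so is its minimal polynomial over $\Frac k\dcroc{Y}$. By proposition \ref{noinv}, the fixed field in $E'$ of any power of $\sigma$ is therefore $k$.

Let $S(A)$ be the group of $A$-algebra automorphisms of $\cA \otimes A$ that are trivial modulo $\MM_A$ and that commute with some positive power of $\sigma$. Let $S(\OO_K) = \varprojlim_N S(\OO_K/\pi^N)$.

\begin{prop}
\label{rep}
The functor $S$ is pro-represented by a ring $\Lambda = \OO_K\dcroc{W_1,\hdots,W_r}/I$ with $r \leq d$, in which the identity element is given by $W=0$.
\end{prop}

\begin{proof}
Since $\cA$ is flat over $\OO_K$, the functor $S$ commutes with fiber products. Its tangent space $S(k[\varepsilon])$ consists of the $k$-derivations of $E'$ that are fixed by a power of $\sigma$. The space of all $k$-derivations has dimension $d$ over $E'$, and the fixed field is $k$, so that $\dim_k S(k[\varepsilon]) \leq d$. The proposition now follows from Schlessinger's criterion (theorem 2.11 of \cite{S68}).
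\end{proof}

In order to show that $r=d$ and $I=0$, we construct many points of $S$. Fix $t_0 \in U$, and let $\psi = \psi_{t_0}$ and $y = \psi(Y) \in \cA^d$.

\begin{lemm}
\label{points}
After shrinking $U$ around $t_0$, there exists $g_t \in S(\OO_K)$ such that $\psi_t = g_t \psi$, for every $t \in U$.
\end{lemm}

\begin{proof}
Let $s \in \cA^d$ lift a $p$-basis of $E'$. The ring $\cA$ is formally smooth over $\OO_K$ for the $\pi$-adic topology (theorem 28.10 of \cite{M86}), and hence formally \'etale over $\OO_K[s]$. Its $\OO_K$-automorphisms $g \equiv 1 \bmod{\pi}$ therefore correspond to the vectors $h = g(s)-s \in \pi \cA^d$, and are given by Taylor's formula in $h$.

The matrix $\partial y/\partial s$ is invertible over $\cE'$. Indeed, a combination of the $\partial/\partial s_i$ that kills $y$ also kills $\psi(\OO_K\dcroc{Y})$ by lemma \ref{taylor}, hence $\psi(\cE_Y)$ by continuity, and hence $\cE'$ by separability. Take $c \geq 0$ such that $\pi^c (\partial y/\partial s)^{-1}$ is integral. If $g$ and $g'$ are trivial modulo $\pi^{c+1}$, then $g(y)-g'(y) = (\partial y/\partial s) \cdot Q \cdot (h-h')$ for some matrix $Q \equiv 1 \bmod{\pi}$. Therefore
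\begin{equation}
\label{inj}
g(y) \equiv g'(y) \bmod{\pi^{N+c}} \quad\text{implies that}\quad g \equiv g' \bmod{\pi^N}.
\end{equation}
Shrink $U$ so that $\psi_t(Y) \equiv y \bmod{\pi^{2c+1}}$. By Hensel's lemma, there exists $g_t \equiv 1 \bmod{\pi^{c+1}}$ such that $g_t(y) = \psi_t(Y)$, and then $g_t \psi = \psi_t$ by lemma \ref{taylor}. By \eqref{inj}, we have $g_{t_0}=1$, and $g_t \bmod{\pi^N}$ is locally constant.

Let $v = u_3^{\circ m}$. By (3) of lemma \ref{family}, we have $\sigma^m g_{v(t)} \psi = g_t \psi \sigma^m = g_t \sigma^m g_{v(t_0)} \psi$, so that by \eqref{inj},
\[ g_{v(t)} = (\sigma^{-m} g_t \sigma^m) \cdot g_{v(t_0)}. \]
Given $t$ and $N$, (W1) allows us to choose $m$ such that $g_{v(t)} \equiv g_t$ and $g_{v(t_0)} \equiv 1$ modulo $\pi^N$. The automorphism $g_t$ then commutes with $\sigma^m$ modulo $\pi^N$.
\end{proof}

We now compare $S$ with the third copy of $D^d$. If $g \in S(A)$ and $t \in \MM_A^d$, then by lemma \ref{taylor} there is a unique map
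\[ \Phi_{g,t} : \OO_K\dcroc{X,Y,T} \to \OO_\cE \otimes A, \qquad (X,Y,T) \mapsto (X,g(y),t), \]
that is congruent to $\phi_{t_0}$ modulo $\MM_A$. By the same lemma, its restrictions to $\OO_K\dcroc{X}$, $\OO_K\dcroc{Y}$ and $\OO_K\dcroc{T}$ are the natural map, $g\psi$ and evaluation at $t$. Let $C(A)$ be the set of pairs $(g,t)$ such that $\Phi_{g,t}$ factors through $R$. Since $\OO_\cE \otimes A$ is a free $A$-module, this is a closed condition, and it defines a closed formal subscheme $C$ of $S \times D^d$. If $t \in U$, then $\Phi_{g_t,t} = \phi_t$, so that $(g_t,t) \in C(\OO_K)$.

Let $\chi$ be the automorphism $g \mapsto \sigma^{-1} g \sigma$ of the group $S$, let $b = g_{u_3(t_0)}$ and let $\alpha(g) = \chi(g) \cdot b$. We have $\psi \sigma = \sigma b \psi$, and hence $\sigma^{-1} g \psi \sigma = \alpha(g) \psi$. By lemma \ref{taylor}, this gives $\sigma^{-1} \Phi_{g,t} \sigma = \Phi_{\alpha(g),u_3(t)}$. Therefore $C$ is invariant under $\alpha \times u_3$.

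\begin{lemm}
\label{finite}
The projections $C \to S$ and $C \to D^d$ are finite.
\end{lemm}

\begin{proof}
Let $A$ be a $k$-algebra and take $(g,t) \in C(A)$. It is enough to show that if $g=1$ or $t=0$, then the coordinates of $(g,t)$ are nilpotent of an order that is bounded independently of $A$, $g$ and $t$. We work in $E \otimes_k A$. A nilpotent element of this ring that is a root of a monic polynomial of degree $n$ over $E$ is nilpotent of order at most $n$.

In $R$, each $T_i$ satisfies a monic equation over $\OO_K\dcroc{X,Y}$. If $g=1$, then $t_i$ therefore satisfies a fixed monic equation over $E$, which proves the claim in this case.

If $t=0$, the same argument applied to $Y_i$ shows that $(g(y_i)-y_i)^q=0$ in $E' \otimes_k A$, for a fixed power $q$ of $p$. By lemma \ref{taylor}, $g$ is trivial on $k\dcroc{Y_1^q,\hdots,Y_d^q} \subset E'$. It is then trivial on the separable closure in $E'$ of the fraction field of this ring, which contains $(E')^{q'}$ for a fixed power $q'$ of $p$. Let $\{e_l\}$ be a basis of $E'$ over $k$, and write $g(z)-z = \sum_l e_l \otimes c_l(z)$ for $z \in E'$. We have $\sum_l e_l^{q'} \otimes c_l(z)^{q'} = 0$, so that $c_l(z)^{q'}=0$ since $k$ is perfect. The automorphism $g$ is trivial modulo the ideal generated by all the $c_l(z)$. This ideal therefore contains the coordinates $W_j(g)$, and $W_j(g)^{q'}=0$.
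\end{proof}

We can now finish the proof of theorem A. The map $\OO_K\dcroc{T} \to \OO(C)$ is injective, since every $t \in U$ lifts to $C$. By lemma \ref{finite}, we have $\dim \Lambda \geq \dim \OO(C) = d+1$. Hence $r=d$ and $I=0$ in proposition \ref{rep}, and $S$ is a formal group of dimension $d$ over $\OO_K$.

Let $C_0$ be a component of $C$ that dominates $D^d$. It is periodic for $\alpha \times u_3$. The set of points $w$ of $S$, with values in the integers of an algebraic closure of $K$, such that $(w,0) \in C_0$ is finite and nonempty. After extending $K$, there is therefore a point $w \in S(\OO_K)$ and $m \geq 1$ such that $\alpha^{\circ m}(w)=w$. If $a = \chi^{\circ m}$, then $\alpha^{\circ m}(g w) = a(g) w$. The image of $C_0$ by $(g,t) \mapsto (g w^{-1},t)$ is then an isogeny between $a$ and $u_3^{\circ m}$. By the definition of $S$, the automorphism $a$ has finite order on $S(k[\varepsilon])$, so that $a$ is wild by (1) and (3) of lemma \ref{transfer}. Finally, $S$ is commutative by proposition \ref{loop}. This proves theorem A.

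\begin{rema}
If $K$ is a finite extension of $\Qp$, then $S$ has finite height. Indeed, $\mathrm{End}(S)/p$ is then finite, so that some $a^{\circ n}-1$ is a multiple of $p$, and $a^{\circ n}-1$ is a finite map by (W2).
\end{rema}

\section{Common factors}
\label{factors}

We now prove theorem B. Let $R$ be the normalization of $\OO(Z)$ and let $F = \Frac R$. By lemmas \ref{prod} and \ref{transfer}, $\Spf R$ is a variety on which $u_1 \times u_2$ induces a wild automorphism. Let $R_i$ be the integral closure of $\OO(Z_i)$ in $R$, and let $R_0 = R_1 \cap R_2$. These rings are stable under $\sigma$. We show that we can take $Z_i' = \Spf R_i$ and $Z_0 = \Spf R_0$.

Let $r = \dim Z - \dim Z_2$. By (1) of theorem \ref{descent} and prime avoidance, there are $x_1,\hdots,x_r$ in the maximal ideal of $\OO(Z_1)$ such that the map from the power series ring $\OO(Z_2)\dcroc{x_1,\hdots,x_r}$ to $R$ is finite. It is injective, since both rings are domains of the same dimension. The fraction field of $\OO(Z_2)\dcroc{x}$ is a regular extension of that of $\OO(Z_2)$, so that the algebraic closure of $\Frac \OO(Z_2)$ in $F$ is a finite extension. Hence $R_2$ is finite over $\OO(Z_2)$, the field $\Frac R_2$ is algebraically closed in $F$, and $R$ is a finite extension of the normal power series ring $R_2\dcroc{x}$. In the same way, $R_1$ is finite over $\OO(Z_1)$ and $R$ is a finite extension of a power series ring $R_1\dcroc{y}$, with $y_1,\hdots,y_s \in R_2$.

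\begin{prop}
\label{coeff}
If $f \in R_1$, then the minimal polynomial of $f$ over $R_2\dcroc{x}$ has its coefficients in $R_0\dcroc{x}$.
\end{prop}

\begin{proof}
Write the minimal equation as $f^n + \sum_{j<n} P_j f^j = 0$ with $P_j \in R_2\dcroc{x}$, and let $c \in R_2$ be a coefficient of one of the $P_j$. We need to show that $c$ is integral over $R_1$.

Let $\lambda$ be an $R_1$-linear map with values in $F$, defined on an $R_1$-submodule of $F$ that contains $R_2\dcroc{x}$. Call $\lambda$ \emph{admissible} if $\lambda(1)=0$ and $\lambda(R_2) \subset R_2$, and if $\lambda$ acts on $R_2\dcroc{x}$ coefficient by coefficient. For such a map we have $\sum_{j<n} \lambda(P_j) f^j = 0$, so that $\lambda(c)=0$ by the minimality of $n$.

Suppose that $K$ has characteristic $0$. Let $V$ be the $F$-vector space of derivations of $F$ spanned by the $\partial/\partial y_j$. It consists of the $R_1$-derivations that send $R$ into a finite $R$-module, and it is therefore stable under $\sigma$. The automorphism $\sigma$ is recurrent on the module $M$ of continuous differentials of $R_2$ over $\OO_K$. By (2) of theorem \ref{descent}, the orthogonal of $V$ in $M \otimes_{R_2} F$ is defined over $\Frac R_2$. The restrictions to $R_2$ of the elements of $V$ are therefore spanned by the restrictions of those $\lambda \in V$ that satisfy $\lambda(R_2) \subset R_2$. These $\lambda$ are admissible, so that $\partial c/\partial y_j = 0$ for all $j$. The minimal polynomial of $c$ over $R_1\dcroc{y}$ then has its coefficients in $R_1$.

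Suppose now that $K$ has characteristic $p$. Let $q$ be a power of $p$, let $F_q = F^q[R_1]$, and let $B = R_2^q[\pi]$. The field $F_q$ is stable under $\sigma$ and contains $B\dcroc{x}$, and $R_2$ is a finite $B$-module. Choose a basis $1,e_1,\hdots,e_l$ of $F_q[R_2]$ over $F_q$ with $e_i \in R_2$, and let $\lambda_i : F_q[R_2] \to F_q$ be the coordinate along $e_i$. We apply (2) of theorem \ref{descent} to the kernel of $R_2 \otimes_B F_q \to F$, after extending scalars from $F_q$ to $F$. This shows that $\lambda_i(R_2) \subset \Frac R_2$. Since $R_2\dcroc{x} = R_2 \cdot B\dcroc{x}$, the product of $\lambda_i$ by a suitable nonzero element of $R_2$ is admissible. Hence $\lambda_i(c)=0$ for all $i$, which means that $c \in F_q$.

The degree of $F_q$ over $\Frac R_1\dcroc{y_1^q,\hdots,y_s^q}$ is at most $[F : \Frac R_1\dcroc{y}]$. The minimal polynomial of $c$ over $R_1\dcroc{y_1^q,\hdots,y_s^q}$ is therefore independent of $q$ for $q \gg 0$. Its coefficients belong to the intersection of these rings, which is $R_1$.
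\end{proof}

Choose $c_1,\hdots,c_l \in R_0 \cap \MM_R$ that generate the ideal $(R_0 \cap \MM_R) \cdot R_1$, and let $B_0 \subset R_0$ be the image of $\OO_K\dcroc{c_1,\hdots,c_l}$. By proposition \ref{coeff}, the local ring $R_1/(c,x)$ is integral over $k$, and hence Artinian. Therefore $R_1$ is finite over $B_0\dcroc{x}$. So is its submodule $R_0\dcroc{x}$, and taking constant terms shows that $R_0$ is finite over $B_0$. Hence $Z_0 = \Spf R_0$ is a variety, of dimension $\dim Z_1 - r = \dim Z_1 + \dim Z_2 - \dim Z$.

Finally, $Z_1' \times_{Z_0} Z_2'$ is finite over $Z_2' \times D^r$, which has the same dimension as $Z$. Its image in $Z_1 \times Z_2$ contains $Z$, so that $Z$ is a component of that image. This proves theorem B.

\section{Invariant subvarieties}
\label{classif}

We first treat the subvarieties of a formal group. Over $k$ and for $p$-divisible groups, the corresponding statement is a case of the main theorem of \cite{C08}.

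\begin{prop}
\label{rigid}
If $a$ is a wild automorphism of a commutative formal group $S$, then after a finite extension of $K$, every periodic subvariety $Z$ of $S$ is the translate of a periodic subgroup by a periodic point.
\end{prop}

\begin{proof}
We can assume that $a(Z)=Z$. Let $H$ be the image of $Z \times Z$ by $(z,z') \mapsto z-z'$. The closed fiber of $Z \times Z \to H$ contains the special fiber of the diagonal. By (1) of theorem \ref{descent}, we have $2 \dim Z - \dim H \geq \dim Z$, so that $\dim H \leq \dim Z$.

The map $a-1$ is finite by (W2), and it sends $Z$ into $H$. It therefore sends $Z$ onto $H$. Since $0 \in H$, after extending $K$ there is a point $w \in Z(\OO_K)$ such that $a(w)=w$. We have $Z-w \subset H$, and hence $Z-w=H$. The difference map then sends $H \times H$ into $H$, so that $H$ is a subgroup.
\end{proof}

We now prove theorem C. We can assume that $Z$ is invariant. If $I \subset \{1,\hdots,n\}$, let $Z_I$ be the image of $Z$ in $D_I = \prod_{i \in I} D_i$.

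\begin{lemm}
\label{dicho}
If $j \notin I$, then either $Z_{I \cup \{j\}} = Z_I \times D_j$, or $Z_{I \cup \{j\}} \to Z_I$ is finite.
\end{lemm}

\begin{proof}
We apply theorem B to $Z_{I \cup \{j\}} \subset Z_I \times D_j$. Since $u_j$ is primitive, the common factor has dimension $0$ or $\dim D_j$. In the first case, $Z_{I \cup \{j\}}$ has the same dimension as the variety $Z_I \times D_j$ and is equal to it. In the second case, it has the same dimension as $Z_I$, and it is finite over $Z_I$ by (1) of theorem \ref{descent}.
\end{proof}

Say that $j$ \emph{depends on} $I$ if $Z_{I \cup \{j\}} \to Z_I$ is finite. This relation is monotone and transitive. If $j$ depends on $I \cup \{i\}$ but not on $I$, then $i$ depends on $I \cup \{j\}$, since otherwise lemma \ref{dicho} would give $Z_{I \cup \{i,j\}} = Z_I \times D_j \times D_i$. We have therefore defined a matroid on $\{1,\hdots,n\}$. Its independent sets are the $I$ such that $Z_I = D_I$, and these include the singletons.

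Take the partition into the connected components $J$ of this matroid (see chapter 4 of \cite{O11}). Two distinct elements are in the same component if and only if they belong to a common circuit, that is a minimal dependent set, and the bases of the matroid are the unions of bases of the components. If $I$ is a basis of $J$, then $Z_J \to D_I$ is finite and dominant. Hence $\dim Z = \sum_J \dim Z_J$, and $Z = \prod_J Z_J$ by lemma \ref{prod}.

If every circuit in $J$ has two elements, then every element of $J$ depends on every other one, and we are in case (1) of the theorem. Suppose that $J$ contains a circuit with at least three elements. For any circuit $I$ and any $i \in I$, the map $Z_I \to D_{I \setminus \{i\}}$ is finite and dominant, so that the $D_i$ with $i \in I$ have the same dimension. If we set the coordinates of all but two of the factors equal to $0$ in $Z_I$, and take a component that dominates one of the two remaining factors, we get an isogeny. The $u_j$ with $j \in J$ are therefore all isogenous. If instead we keep three factors, and take a component that dominates the product of two of them, we get a subvariety to which theorem A applies. There are therefore $S$, $a$ and $m$ as in that theorem, and isogenies $C_j \subset D_j \times S$ between $u_j^{\circ m}$ and $a$ for all $j \in J$.

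The variety $\prod_j C_j$ is finite and dominant over $D_J$ and over $S^J$. Take a component of the inverse image of $Z_J$ in $\prod_j C_j$ that dominates $Z_J$, and let $H$ be its image in $S^J$. This is a periodic subvariety, of the same dimension as $Z_J$. By proposition \ref{rigid}, after translating each $C_j$ by a periodic point of $S$, we can assume that $H$ is a subgroup. The image of $H$ by the correspondence $\prod_j C_j$ contains $Z_J$ and has dimension at most $\dim H$, so that $Z_J$ is one of its components. This proves theorem C.

To prove corollary C, note that a coordinate on a subvariety of $D^n$ is either dominant or constant. The constant coordinates split off as points, and for the others only case (1) of theorem C can occur. Now apply this to the graph of $h$ in $D^{n+1}$. Since $X_1,\hdots,X_n$ are independent on the graph, the factor that contains the last coordinate contains at most one of them, and $h$ does not involve the others.

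\begin{rema}
\label{field}
All of our definitions make sense with $k$ in place of $\OO_K$. Theorems A and C and corollary C hold in that setting, as we see by extending scalars from $k$ to $\OO_K = k\dcroc{\pi}$. This operation preserves the hypotheses of theorem A and commutes with the formation of the $Z_I$. We then reduce $S$, $a$, $H$ and the $C_j$ modulo the maximal ideal of $\OO_L$, and replace $H$ and the $C_j$ by suitable reduced components; $H$ remains a subgroup since $k$ is perfect. Primitivity is only used in lemma \ref{dicho}, which we prove over $k$ before extending scalars: the proofs of theorem \ref{descent} and theorem B apply over $k$, with $\pi$ omitted.
\end{rema}

\begin{prop}
\label{mult}
If $u(X) \in X \cdot \OO_K\dcroc{X}$ is of group type, and if $\lambda$ and $\lambda'$ are the multipliers of two periodic points of $u$, then $\lambda^i = (\lambda')^j$ for some $i,j \geq 1$.
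\end{prop}

\begin{proof}
Let $C$ be an isogeny between $u^{\circ m}$ and an automorphism $a$ of a formal group $S$, and let $z$ be a periodic point of $u$. Choose a point $c$ above $z$ in the normalization of $\Spec \OO(C)[1/\pi]$, and let $w$ be its image in $S$. Some iterate $u^{\circ mn} \times a^{\circ n}$ fixes $c$ and its residue field, and has a multiplier $\mu$ at $c$. If $e$ and $e'$ are the ramification indices of the two projections at $c$, then $(u^{\circ mn})'(z) = \mu^e$ and $(a^{\circ n})'(w) = \mu^{e'}$, once $K$ has been extended so that $z$ and $w$ are rational. As translation by $w$ commutes with $a^{\circ n}$, we have $(a^{\circ n})'(w) = a'(0)^n$. A positive power of the multiplier of $z$ is therefore a positive power of $a'(0)$.
\end{proof}

\begin{exem}
The series $u(X) = (1+p)X + X^2$ over $\Zp$ is wild, since its reduction is a polynomial of degree $2$. Its fixed points $0$ and $-p$ have multipliers $1+p$ and $1-p$. A relation $(1+p)^i = (1-p)^j$ with $i,j \geq 1$ forces $p+1$ and $p-1$ to have the same prime factors, so that $p=3$. Corollary C therefore applies to $u$ if $p \neq 3$. If $p=3$, then $u(X) = 4X+X^2$ is the Chebyshev series that appears in \S 3 of \cite{B19}. It is semi-conjugate to the automorphism $(1+X)^2-1$ of $\mathbf{G}_m$ by $X^2/(1+X)$, and the image of the graph of the group law is an invariant surface in $D^3$ that is not a product.
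\end{exem}

\providecommand{\bysame}{\leavevmode ---\ }
\providecommand{\og}{``}
\providecommand{\fg}{''}
\providecommand{\smfandname}{\&}

\end{document}
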